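\documentclass[a4paper,11pt,DIV=15,parskip=half-,abstract=true]{scrartcl}

\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,mathtools,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{mathrsfs}
\usepackage[hidelinks]{hyperref}

\title{Embedded minimal surfaces in real projective three-space with prescribed topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\providecommand{\R}{\mathbb{R}}
\newcommand{\Cx}{\mathbb{C}}
\providecommand{\N}{\mathbb{N}}
\providecommand{\Z}{\mathbb{Z}}
\providecommand{\Sp}{\mathbb{S}}
\newcommand{\Tor}{\mathbb{T}}
\providecommand{\RP}{\mathbb{RP}}
\providecommand{\hsd}{\mathscr{H}}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\sk{\langle}{\rangle}
\DeclarePairedDelimiter\interval{]}{[}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Per}{Per}
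\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\maketitle

\begin{abstract}
Lawson proved that every closed orientable surface embeds minimally in the round three-sphere.
We solve the corresponding problem in the round projective space $\RP^3$:
a closed surface which embeds in $\RP^3$ also embeds minimally, unless it is the sphere or the connected sum of three projective planes.
The missing cases are supplied by antipodally symmetric minimal surfaces in $\Sp^3$ of every even genus $g\geq4$, which we obtain from an equivariant variational problem in which genus cannot be lost.
Their areas are less than $10\pi$, and as $g\to\infty$ they converge to a self-intersecting Klein bottle.
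We also show that each of Lawson's ruled tori and Klein bottles is a limit of embedded minimal surfaces.
\end{abstract}

\section{Introduction}\label{sec:intro}

One of the first questions about minimal surfaces in a given ambient space is which topological types occur.
For closed embedded surfaces in the round sphere $\Sp^3$ it was answered by Lawson \cite{Lawson1970}, who realised every orientable type.
Answers are also known in $\Sp^2\times\Sp^1$, by Manzano, Plehnert and Torralbo \cite{MPT}, and for free boundary surfaces in the unit ball and nonorientable surfaces in $\Sp^4$, by Karpukhin, Kusner, McGrath and Stern \cite{KKMS2024,KKMS2026}.
This article concerns the round projective space $\RP^3=\Sp^3/\{\pm1\}$.

\begin{definition}
Given $1\leq h\in\N$, let $N_h$ be the connected sum of $h$ projective planes, so that $\chi(N_h)=2-h$.
A surface $\Sigma\subset\Sp^3$ is called \emph{antipodally symmetric} if $-\Sigma=\Sigma$.
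\end{definition}

A closed, connected, embedded, antipodally symmetric surface of genus $g$ projects to an embedded surface in $\RP^3$ with Euler characteristic $1-g$.
If $g$ is even, this quotient is $N_{g+1}$.
By work of Bredon and Wood \cite{BredonWood1969}, $N_h$ embeds smoothly in $\RP^3$ exactly when $h$ is odd.

Lawson's surfaces $\xi_{k,l}$ have genus $kl$ and are antipodally symmetric when $k$ and $l$ have the same parity.
They give minimal embeddings in $\RP^3$ of all orientable surfaces of positive genus, and of $N_h$ for $h\equiv1\pmod 4$.
The genus six surface of Karcher, Pinkall and Sterling \cite{KPS1988} accounts for $N_7$.
In the other direction, the sphere is excluded by Frankel's theorem \cite{Frankel1966}, and $N_3$ is excluded by the two-piece property of Ros \cite{Ros1995}.
So there is an obstruction beyond the topological one, and it lies in the residue class which Lawson's surfaces miss.
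More recent constructions include the surfaces of low genus in $\RP^3$ and in lens spaces by Li, Wang and Yao \cite{LWY}, the surfaces of even genus in $\Sp^3$ by Schulz and Wiygul \cite{SchulzWiygul}, and the surfaces spanning a great circle by Bernstein and Ketover \cite{BernsteinKetover}.
To our knowledge, the cases $h=11,15,19,\ldots$ have nevertheless remained open.
We show that all of them occur.

\begin{theorem}\label{thm:classification}
A closed, connected surface admits a minimal embedding in $\RP^3$ if and only if it is orientable with positive genus or diffeomorphic to $N_h$ for some odd $h\neq3$.
\end{theorem}

To describe the new surfaces, we regard $\Sp^3$ as the unit sphere in $\Cx^2$ with coordinates $(z,w)$.
The torus $\Tor=\{(\alpha,\beta)\in\Cx^2\mid\abs\alpha=\abs\beta=1\}$ acts isometrically by $(z,w)\mapsto(\alpha z,\beta w)$.
For odd $m\geq1$ we set
\begin{align}\label{eqn:group}
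G_m\vcentcolon=\{\pm(\omega,\omega^{-2})\mid\omega^m=1\}\subset\Tor.
\end{align}
This is a cyclic group of order $2m$ containing the antipodal map.
It acts freely, because $m$ is odd, and $L_m\vcentcolon=\Sp^3/G_m$ is the lens space $L(2m,m-2)$.
In particular, $L_1=\RP^3$.
For coprime positive integers $a,b$ we also set
\begin{align}\label{eqn:helicoid}
K_{a,b}\vcentcolon=\{(z,w)\in\Sp^3\mid\im(z^aw^b)=0\}.
\end{align}
Up to congruence, this is the image of Lawson's ruled minimal torus or Klein bottle $\tau_{a,b}$.
It intersects itself along $\{z=0\}$ if $a\geq2$ and along $\{w=0\}$ if $b\geq2$, and it is embedded elsewhere.

\begin{theorem}\label{thm:main}
For every even $g\geq4$ there is a closed, connected, embedded minimal surface $\Xi_g\subset\Sp^3$ of genus $g$ which is invariant under $G_{g-1}$, and hence antipodally symmetric.
It satisfies
\[
\area(\Xi_g)<\area(K_{2,1})=4\pi\int_0^{\pi/2}\sqrt{1+3\sin^2s}\,ds<10\pi.
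\]
\end{theorem}

We expect that $\Xi_4$ is congruent to $\xi_{2,2}$ and that $\Xi_6$ is congruent to the surface from \cite{KPS1988}, but we neither prove nor use this.
The same family settles the nonorientable realisation problem in infinitely many lens spaces, where no exceptional case appears.

\begin{corollary}\label{cor:lens}
Let $m\geq3$ be odd.
Every closed, connected, nonorientable surface which embeds smoothly in the round lens space $L(2m,m-2)$ also embeds minimally.
These are the surfaces $N_h$ with odd $h\geq3$.
\end{corollary}

The first area bound in Theorem~\ref{thm:main} is asymptotically sharp, as the next result shows.

\begin{theorem}\label{thm:high_genus}
After applying suitable rotations in $\Tor$, the surfaces $\Xi_g$ converge as $g\to\infty$ to the Klein bottle $K_{2,1}$ as varifolds with multiplicity one.
More generally, every $K_{a,b}$ is a multiplicity one varifold limit of closed, embedded minimal surfaces in $\Sp^3$.
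In both statements the convergence is smooth outside the circles of self-intersection.
\end{theorem}

Unions of Clifford tori have been desingularised by Choe and Soret \cite{ChoeSoret} and by Kapouleas and Wiygul \cite{KapouleasWiygul}.
In Theorem~\ref{thm:high_genus} the limit is a single immersed surface.

We construct $\Xi_g$ in Section~\ref{sec:existence} and prove Theorem~\ref{thm:high_genus} in Section~\ref{sec:high_genus}.
Section~\ref{sec:classification} treats the obstruction in genus two and completes the proofs of Theorem~\ref{thm:classification} and Corollary~\ref{cor:lens}.

Our strategy comes from the construction of self-shrinkers with arbitrary genus by Buzano, Nguyen and Schulz \cite{BNS}, which builds on Ketover \cite{Ketover} and on Carlotto, Franz and Schulz \cite{CFS}.
A variational method bounds the genus only from above.
In \cite{BNS} the symmetry group is matched to the desired genus so that the Riemann--Hurwitz formula forbids the intermediate values, while symmetries exchanging the two sides of the surface keep the problem nontrivial.
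Here the antipodal map exchanges the sides, and the dihedral group is replaced by the freely acting group $G_{g-1}$.
The Riemann--Hurwitz formula then forbids every genus below $g$, including zero, so we can minimise area instead of using min-max.

The two other ingredients of the existence proof are classical.
The fact that $L(2m,m-2)$ contains $N_3$ follows from \cite{BredonWood1969} (see also Rubinstein \cite{Rubinstein1978} for one-sided surfaces in lens spaces), and the minimisation theory is due to Meeks, Simon and Yau \cite{MSY1982}.
The idea of lifting minimal surfaces from spherical space forms to $\Sp^3$ also appears in the work of Pitts and Rubinstein \cite{PittsRubinstein} and in \cite{Ketover}.
Our contribution is the choice of the coverings $\RP^3\to L_m$, which reach every missing topological type, together with the explicit model giving the area bound and the identification of the limits.

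\section{Existence of antipodally symmetric minimal surfaces with given genus}\label{sec:existence}

Throughout the article we use the coordinates $z=e^{i\theta}\cos s$ and $w=e^{i\varphi}\sin s$ with $s\in[0,\frac\pi2]$.
Homology and cohomology have coefficients in $\Z_2$.

Outside the circles $\{z=0\}$ and $\{w=0\}$, the set $K_{a,b}$ consists of two congruent annuli.
One of them is parametrised by $(s,t)\mapsto(e^{ibt}\cos s,e^{-iat}\sin s)$ with $t\in\R/2\pi\Z$.
Therefore,
\begin{align}\label{eqn:area}
\area(K_{a,b})&=4\pi\int_0^{\pi/2}\ell(s)\,ds, &
\ell(s)&\vcentcolon=\sqrt{b^2\cos^2s+a^2\sin^2s}.
\end{align}
By the Cauchy--Schwarz inequality, $\area(K_{2,1})\leq\sqrt{10}\,\pi^2<10\pi$.

\subsection{Construction of the competitors}

We resolve the double circle of $K_{2,1}$ by adding a second monomial to its equation.
Given an odd integer $m\geq3$ and $\varepsilon>0$, let
\begin{align*}
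P_\varepsilon(z,w)&\vcentcolon=\im(z^2w+\varepsilon w^m), &
S_\varepsilon&\vcentcolon=\{(z,w)\in\Sp^3\mid P_\varepsilon(z,w)=0\}.
\end{align*}
The function $P_\varepsilon$ is odd, and it is invariant under $(\omega,\omega^{-2})$ whenever $\omega^m=1$.
Hence $S_\varepsilon$ is $G_m$-invariant.

\begin{lemma}\label{lem:competitor}
For every odd $m\geq3$ the following hold.
\begin{enumerate}[label={\normalfont(\roman*)},nosep]
\item\label{lem:competitor-i} For all $\varepsilon>0$, the set $S_\varepsilon$ is a smooth, connected, embedded surface of genus $m+1$.
\item\label{lem:competitor-ii} The surfaces $S_\varepsilon/G_m\subset L_m$ are mutually isotopic, have Euler characteristic $-1$ and represent a nonzero class in $H_2(L_m)$.
\item\label{lem:competitor-iii} As $\varepsilon\to0$, the surfaces $S_\varepsilon$ converge as varifolds to $K_{2,1}$ with multiplicity one.
\end{enumerate}
\end{lemma}

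\begin{proof}
We first check that $0$ is a regular value of $P_\varepsilon$ on $\Sp^3$.
Where $w=0$, we have $dP_\varepsilon=\im(z^2\,dw)\neq0$.
On the circle $\{z=0\}$, the function $P_\varepsilon=\varepsilon\sin(m\varphi)$ has only simple zeros.
Now suppose that $P_\varepsilon$ and the two derivatives
\begin{align*}
\partial_\theta P_\varepsilon&=2\re(z^2w), &
\partial_\varphi P_\varepsilon&=\re(z^2w)+m\varepsilon\re(w^m)
\end{align*}
vanish at a point with $zw\neq0$.
Then $\varepsilon\im(w^m)=-\im(z^2w)\neq0$ at this point, and so
\begin{align*}
\partial_sP_\varepsilon
&=(\cot s-2\tan s)\im(z^2w)+m\varepsilon\cot s\,\im(w^m)\\
&=-\bigl(2\tan s+(m-1)\cot s\bigr)\im(z^2w)\neq0.
\end{align*}
Thus $S_\varepsilon$ is smooth and embedded, and it depends smoothly on $\varepsilon>0$.

To find its topology, write $m=2k+1$ and $w=\sqrt{1-\abs z^2}\,e^{i\varphi}$.
Then $P_\varepsilon=\abs wf$, where
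\[
f(z,\varphi)\vcentcolon=\im(z^2e^{i\varphi})+\varepsilon(1-\abs z^2)^k\sin(m\varphi)
\]
is a smooth function on the solid torus $\{\abs z\leq1\}\times\R/2\pi\Z$.
On the boundary torus, $f=\sin(2\theta+\varphi)$.
Hence $\hat S\vcentcolon=\{f=0\}$ is a compact surface with boundary, and $\varphi$ has no critical points on $\partial\hat S$.
We recover $S_\varepsilon$ by attaching $\partial\hat S$ to the circle $\{w=0\}$ along a two-sheeted covering.
In particular, $\chi(S_\varepsilon)=\chi(\hat S)$.

Consider the fibres of $\varphi\colon\hat S\to\R/2\pi\Z$ as subsets of the unit disc.
If $\sin(m\varphi)=0$, the fibre is a pair of perpendicular diameters.
Otherwise it is given in polar coordinates $z=re^{i\theta}$ by
\[
\sin(2\theta+\varphi)=-\varepsilon\sin(m\varphi)\,r^{-2}(1-r^2)^k.
\]
On $\interval{0,1}$ the function $r^{-2}(1-r^2)^k$ decreases from $\infty$ to $0$ with negative derivative.
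Such a fibre is therefore regular, and it consists of two radial graphs with endpoints on the unit circle.
In both cases every point of the fibre is joined to $\partial\hat S$, so $S_\varepsilon$ is connected.

The critical points of $\varphi$ on $\hat S$ are the $2m$ points $(0,\varphi_0)$ with $\sin(m\varphi_0)=0$.
Near each of them, $\hat S$ is a graph
\[
\varphi-\varphi_0=\pm(m\varepsilon)^{-1}\im(z^2e^{i\varphi_0})+O(\abs z^3),
\]
so they are nondegenerate saddles.
The Poincar\'e--Hopf theorem, applied to a gradient-like vector field tangent to $\partial\hat S$, gives $\chi(\hat S)=-2m$.
This proves \ref{lem:competitor-i}.

Since $G_m$ acts freely, the quotients $S_\varepsilon/G_m$ form a smooth family of embedded surfaces with Euler characteristic $-1$.
As $P_\varepsilon$ is odd, a generic path between two antipodal points crosses $S_\varepsilon$ an odd number of times.
It projects to a loop in $L_m$ whose intersection number with $S_\varepsilon/G_m$ is nonzero modulo $2$.
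This proves \ref{lem:competitor-ii}.

Outside $\{z=0\}$, zero is a regular value of $\im(z^2w)$, so there $S_\varepsilon\to K_{2,1}$ locally smoothly with multiplicity one.
By Crofton's formula and B\'ezout's theorem, the algebraic surface $S_\varepsilon\subset\R^4$ has area at most $C\delta^2$ in any ball of radius $\delta$, where $C$ depends only on $m$.
The $\delta$-neighbourhood of the circle $\{z=0\}$ is covered by $O(\delta^{-1})$ such balls.
The area of $S_\varepsilon$ in this neighbourhood is thus $O(\delta)$ uniformly in $\varepsilon$, and \ref{lem:competitor-iii} follows.
\end{proof}

\subsection{Minimisation procedure}

A \emph{compression} of an embedded surface is the surgery along a disc which meets the surface exactly in its boundary: an annulus is replaced by two parallel copies of the disc.
The boundary of the disc is allowed to be inessential in the surface.
A compression preserves the homology class and does not increase the dimension of the first homology.
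We use the following result; see \cite{BBEN} for another application to one-sided surfaces.

\begin{theorem}[{Meeks--Simon--Yau \cite[Theorem 1 and Remark 3.27]{MSY1982}}]\label{thm:MSY}
Let $\{M_j\}_{j\in\N}$ be closed, embedded, mutually isotopic surfaces in a closed Riemannian three-manifold, whose areas converge to the infimum $A>0$ of the area in their isotopy class.
Then there are disjoint, closed, connected, smoothly embedded minimal surfaces $\Gamma_1,\ldots,\Gamma_r$ and positive integers $n_1,\ldots,n_r$ such that the following hold along a subsequence.
\begin{enumerate}[label={\normalfont(\roman*)}]
\item\label{thm:MSY-i} The area measures of $M_j$ converge to that of $n_1\Gamma_1+\ldots+n_r\Gamma_r$.
\item\label{thm:MSY-ii} After finitely many compressions, $M_j$ is isotopic to a disjoint union of the following surfaces: those $\Gamma_i$ for which $n_i$ is odd, the boundaries of $\lfloor n_i/2\rfloor$ tubular neighbourhoods of each $\Gamma_i$, and a closed, possibly empty surface whose area tends to zero as $j\to\infty$.
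\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:minimiser}
For every odd $m\geq3$ there is a closed, connected, embedded minimal surface $\Gamma\subset L_m$ which is nonzero in $H_2(L_m)$ and satisfies
\begin{align*}
\chi(\Gamma)&\geq-1, & 2m\area(\Gamma)&<\area(K_{2,1}).
\end{align*}
\end{lemma}

\begin{proof}
Let $A$ be the infimum of the area in the isotopy class of $S_1/G_m$.
By the isoperimetric inequality, a closed surface of sufficiently small area in $L_m$ is null-homologous.
Hence $A>0$ by Lemma~\ref{lem:competitor}\,\ref{lem:competitor-ii}.
Parts \ref{lem:competitor-ii} and \ref{lem:competitor-iii} of that lemma give $2mA\leq\area(K_{2,1})$.
If equality held, then $\{S_{1/j}/G_m\}_j$ would be a minimising sequence converging to $K_{2,1}/G_m$.
This set has a curve of transversal self-intersection, which contradicts Theorem~\ref{thm:MSY}\,\ref{thm:MSY-i}.
Thus $2mA<\area(K_{2,1})$.

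Now apply Theorem~\ref{thm:MSY} to any minimising sequence.
The union described in \ref{thm:MSY-ii} is nonzero in homology.
The boundaries of tubular neighbourhoods are null-homologous, and so is the surface of small area when $j$ is large.
Hence some $\Gamma\vcentcolon=\Gamma_i$ with odd $n_i$ is nonzero in $H_2(L_m)$.
It is diffeomorphic to a component of a surface obtained from $S_1/G_m$ by compressions.
Therefore $\dim H_1(\Gamma)\leq3$, which means $\chi(\Gamma)\geq-1$.
Finally, $\area(\Gamma)\leq A$ by \ref{thm:MSY-i}.
\end{proof}

\subsection{Determining the genus}

So far we only have an inequality for $\chi(\Gamma)$.
The next lemma plays the role of the structure lemma for equivariant surfaces in \cite[\S\,2.3]{BNS}.
It does not require minimality.
The parity statement is due to Bredon and Wood \cite{BredonWood1969}.

\begin{lemma}\label{lem:genus}
Let $m\geq1$ be odd, let $\Gamma\subset L_m$ be a closed, connected, embedded surface which is nonzero in $H_2(L_m)$, and let $\Sigma\subset\Sp^3$ be its preimage.
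\begin{enumerate}[label={\normalfont(\roman*)},nosep]
\item\label{lem:genus-i} $\Sigma$ is connected. Its two sides are exchanged by the antipodal map and preserved by the subgroup of order $m$ in $G_m$.
\item\label{lem:genus-ii} $\chi(\Gamma)$ is odd and $\Sigma$ has genus $1-m\chi(\Gamma)$.
\item\label{lem:genus-iii} If $m\geq3$, then $\chi(\Gamma)\leq-1$, so $\Sigma$ has genus at least $m+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every component of $\Sigma$ separates $\Sp^3$.
Hence the components of $\Sigma$ are the edges of a finite tree whose vertices are the components of $\Sp^3\setminus\Sigma$.
The group $G_m$ acts on this tree, and it is transitive on the edges because $\Gamma$ is connected.
Suppose that $G_m$ fixes a vertex.
Then all edges meet this vertex, and the corresponding domain projects to a domain in $L_m$ with boundary $\Gamma$.
This is impossible because $\Gamma$ is nonzero in homology.
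The centre of the tree is fixed by every automorphism, so it must be the midpoint of an edge.
By transitivity there is only one edge, and the action on its endpoints defines a nontrivial homomorphism $G_m\to\Z_2$.
This homomorphism vanishes on the subgroup of odd order $m$, so it does not vanish on $-1$.
This proves \ref{lem:genus-i}.

By \ref{lem:genus-i}, the surface $M=\Sigma/\{\pm1\}$ is one-sided in $\RP^3$.
Some loop crosses it exactly once, so it is Poincar\'e dual to the generator $x\in H^1(\RP^3)$.
The first Stiefel--Whitney class of its normal bundle is $x|_M$.
As $\RP^3$ is orientable, also $w_1(M)=x|_M$.
Modulo $2$ we obtain
\[
\chi(M)=\sk{w_1(M)^2,[M]}=\sk{x^3,[\RP^3]}=1.
\]
The coverings $\Sigma\to M\to\Gamma$ are unbranched, so the Riemann--Hurwitz formula reads $\chi(\Sigma)=2\chi(M)=2m\chi(\Gamma)$.
This proves \ref{lem:genus-ii}.
If $m\geq3$, then $1-m\chi(\Gamma)\geq0$ forces $\chi(\Gamma)\leq0$, and \ref{lem:genus-iii} follows because $\chi(\Gamma)$ is odd.
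\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $m=g-1$, let $\Gamma\subset L_m$ be given by Lemma~\ref{lem:minimiser}, and let $\Xi_g\subset\Sp^3$ be its preimage.
This is a closed, embedded, $G_m$-invariant minimal surface with area $2m\area(\Gamma)<\area(K_{2,1})$.
Lemmas \ref{lem:minimiser} and \ref{lem:genus} together give $\chi(\Gamma)=-1$, and they show that $\Xi_g$ is connected with genus $m+1=g$.
The value of $\area(K_{2,1})$ was computed in \eqref{eqn:area}.
\end{proof}

The round metric was needed only for the area bound.
Thus $N_h$ embeds minimally for all odd $h\geq5$ with respect to every $\Tor$-invariant metric on $\RP^3$, for example every Berger metric.

\section{Behaviour for high genus}\label{sec:high_genus}

Fix coprime positive integers $a,b$, write $K=K_{a,b}$, and let
\begin{align*}
\Tor^{\pm}\vcentcolon=\{(\alpha,\beta)\in\Tor\mid\alpha^a\beta^b=\pm1\}.
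\end{align*}
Then $\Tor^+=\{(e^{ibt},e^{-iat})\mid t\in\R\}$ is a circle of index two in the group $\Tor^+\cup\Tor^-$.
Let $G$ be a subgroup of $\Tor^+\cup\Tor^-$ which meets $\Tor^-$.
We call a measurable set $E\subset\Sp^3$ \emph{$G$-equivariant} if, up to negligible sets, it is preserved by $G\cap\Tor^+$ and mapped to its complement by each element of $G\cap\Tor^-$.
The basic example is
\[
E_K\vcentcolon=\{(z,w)\in\Sp^3\mid\im(z^aw^b)>0\},
\]
whose perimeter is $\Per(E_K)=\area(K)$.
Both parts of Theorem~\ref{thm:high_genus} follow from the next lemma.

\begin{lemma}\label{lem:limit}
Let $H_j\subset\Tor^+\cup\Tor^-$ be finite subgroups which meet $\Tor^-$ and whose orders tend to infinity.
Let $\Sigma_j\subset\Sp^3$ be closed, embedded minimal surfaces bounding $H_j$-equivariant domains $E_j$, and suppose that $\area(\Sigma_j)\leq\area(K)$.
Then there are $\rho_j\in\Tor$ such that $\rho_j\Sigma_j\to K$ as varifolds with multiplicity one, and smoothly outside the self-intersections of $K$.
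\end{lemma}

\begin{proof}
We use compactness for sets of finite perimeter and Allard's compactness theorem \cite{Allard1972}.
Any subsequence has a further subsequence along which $E_j\to E$ in $L^1$ and $\Sigma_j$ converges to a stationary integral varifold $V$.
Let $\mu_V$ be the weight measure of $V$ and $\mu_E$ the perimeter measure of $E$.
By lower semicontinuity,
\begin{align}\label{eqn:lsc}
\mu_E&\leq\mu_V, & \Per(E)&\leq\mu_V(\Sp^3)\leq\area(K).
\end{align}

\emph{Claim 1.} The set $E$ is $(\Tor^+\cup\Tor^-)$-equivariant.

\begin{proof}[Proof of Claim 1]
The groups $H_j\cap\Tor^+$ are subgroups of a circle whose orders tend to infinity, and $H_j\cap\Tor^-$ is a coset of $H_j\cap\Tor^+$.
Hence every $\rho\in\Tor^\pm$ is a limit of elements $h_j\in H_j\cap\Tor^\pm$.
The torus acts continuously and isometrically on $L^1(\Sp^3)$, so $h_jE_j\to\rho E$ in $L^1$.
The claim now follows from the equivariance of $E_j$.
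\end{proof}

\emph{Claim 2.} We have $\Per(E)\geq\area(K)$, and equality implies $E=\rho E_K$ for some $\rho\in\Tor$.

\begin{proof}[Proof of Claim 2]
On $\{zw\neq0\}$ the circle $\Tor^+$ acts freely.
Its orbits are parametrised by $s\in\interval{0,\frac\pi2}$ and $\psi\vcentcolon=a\theta+b\varphi\in\R/2\pi\Z$, and they have length $2\pi\ell(s)$ with $\ell$ as in \eqref{eqn:area}.
Since
\[
\abs{\nabla\psi}^2=\frac{a^2}{\cos^2s}+\frac{b^2}{\sin^2s}=\frac{\ell^2}{\sin^2s\,\cos^2s},
\]
the metric of the orbit space is $ds^2+\ell^{-2}\sin^2s\,\cos^2s\,d\psi^2$.

By Claim 1, the indicator function of $E$ agrees almost everywhere with a function $u(s,\psi)$ of locally bounded variation which satisfies
\begin{align}\label{eqn:odd}
u(s,\psi+\pi)=1-u(s,\psi).
\end{align}
Let $J$ be the reduced boundary of $\{u=1\}$ and $(n_s,n_\psi)$ its unit normal with respect to the flat metric $ds^2+d\psi^2$.
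Let $v(s)$ be the total variation of $u(s,\cdot)$ on the circle.
Integrating over the orbits and then slicing, we obtain
\begin{align*}
\Per(E)&=2\pi\int_J\sqrt{\ell^2n_\psi^2+\sin^2s\,\cos^2s\;n_s^2}\,d\hsd^1\\
&\geq2\pi\int_J\ell\,\abs{n_\psi}\,d\hsd^1
=2\pi\int_0^{\pi/2}\ell(s)v(s)\,ds.
\end{align*}
By \eqref{eqn:odd}, the function $u(s,\cdot)$ is nonconstant for almost every $s$, so $v(s)\geq2$.
With \eqref{eqn:area} this gives $\Per(E)\geq\area(K)$.

If equality holds, then $n_s=0$ almost everywhere on $J$ and $v=2$ almost everywhere.
So $u$ is independent of $s$ and is the indicator function of an arc.
By \eqref{eqn:odd} this arc is a half circle, which means that $E=\rho E_K$ for some $\rho\in\Tor$.
\end{proof}

\emph{Conclusion.}
Claim 2 forces equality throughout \eqref{eqn:lsc}.
Hence $\mu_V=\mu_E$ is the area measure of $\rho K$, and the integral varifold $V$ is $\rho K$ with multiplicity one.
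This applies to every subsequential limit.
Varifold convergence is metrisable under a uniform mass bound, so the distance from $\Sigma_j$ to the compact family $\{\rho K\mid\rho\in\Tor\}$ tends to zero.
We can therefore choose $\rho_j\in\Tor$ with $\rho_j\Sigma_j\to K$.
Near every point at which $K$ is smoothly embedded, the convergence is smooth by Allard's regularity theorem \cite{Allard1972}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:high_genus}]
Let $(a,b)=(2,1)$.
Then $(\omega,\omega^{-2})\in\Tor^+$ and $-1\in\Tor^-$.
By Lemma~\ref{lem:genus}\,\ref{lem:genus-i}, each side of $\Xi_g$ is $G_{g-1}$-equivariant.
The first statement thus follows from Lemma~\ref{lem:limit} and the area bound in Theorem~\ref{thm:main}.

Now let $(a,b)$ be arbitrary.
If $a+b$ is odd, we set $\sigma=(-1,-1)$.
Otherwise $a$ and $b$ are both odd, and we set $\sigma=(i,\pm i)$ with the sign for which $a\pm b\equiv2\pmod4$.
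In both cases $\sigma\in\Tor^-$.
Given a prime $p$ which does not divide $2ab$, let $H_p$ be the group generated by $\sigma$ and $(e^{2\pi ib/p},e^{-2\pi ia/p})$.
It is cyclic of order $2p$ or $4p$.
Its elements of prime order have no fixed points on $\Sp^3$, so $H_p$ acts freely.

The class of $H_p$-equivariant sets is closed in $L^1$ and contains $E_K$.
Hence it contains a set $E_p$ of least perimeter, and $\Per(E_p)\leq\area(K)$.
The images of a sufficiently small ball under $H_p$ are pairwise disjoint.
Any modification of $E_p$ in such a ball therefore extends to an equivariant modification, which changes the perimeter by the same amount in each image of the ball.
It follows that $E_p$ minimises perimeter locally among all sets.
By the regularity theory for minimising boundaries \cite[\S\,37]{Simon1983}, it is bounded by a smooth, closed, embedded minimal surface.
Lemma~\ref{lem:limit} applies to these surfaces as $p\to\infty$.
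\end{proof}

\section{Obstructions and classification}\label{sec:classification}

For $m=1$, Lemma~\ref{lem:genus} does not exclude the great sphere, so the method of Section~\ref{sec:existence} gives nothing in genus two.
In fact no such surface exists.
To our knowledge this goes back to Ros \cite{Ros1995}.
We claim no novelty for it, and we include a proof from the following theorem for completeness.

\begin{theorem}[Ros \cite{Ros1995}]\label{thm:Ros}
Let $\Sigma\subset\Sp^3$ be a closed, embedded minimal surface which is not totally geodesic.
Then every great sphere divides $\Sigma$ into exactly two connected components.
\end{theorem}

\begin{lemma}\label{lem:genus_two}
No closed, embedded minimal surface of genus two in $\Sp^3$ is antipodally symmetric.
\end{lemma}

\begin{proof}
Suppose that $\Sigma$ is such a surface, with unit normal $\nu\colon\Sigma\to\R^4$.
The quotient $\Sigma/\{\pm1\}$ has Euler characteristic $-1$ and is therefore nonorientable.
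So the antipodal map reverses the orientation of $\Sigma$.
It preserves the orientation of $\Sp^3$, and hence $\nu(-x)=\nu(x)$ for all $x\in\Sigma$.

Since $\chi(\Sigma)\neq0$, there is an umbilic point $x_0\in\Sigma$.
Let $e=\nu(x_0)=\nu(-x_0)$ and consider $f(x)=\sk{x,e}$ on $\Sigma$.
This is a nonzero solution of $\Delta f=-2f$.
The second fundamental form vanishes at $\pm x_0$, so $f$ vanishes to order at least three at both points.
Near a zero of order $k$, the nodal set $Z=\{f=0\}$ consists of $k$ curves crossing at equal angles \cite{Cheng1976}.
Thus $Z$ is a finite graph, possibly with some additional circles, whose vertices are the zeros $x$ of order $k_x\geq2$.
Consequently,
\[
\chi(Z)=-\sum_x(k_x-1)\leq-4.
\]
Let $U$ be a regular neighbourhood of $Z$ in $\Sigma$.
By Theorem~\ref{thm:Ros}, the closure of $\Sigma\setminus U$ consists of two connected surfaces $\Omega_\pm$ with nonempty boundary.
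Hence
\[
-2=\chi(\Sigma)=\chi(Z)+\chi(\Omega_+)+\chi(\Omega_-)\leq-4+1+1.
\]
Equality must hold.
So $\pm x_0$ are the only vertices, $\chi(Z)=-4$, and $\Omega_\pm$ are discs.
In particular, $U$ has exactly two boundary circles.

The graph $Z$ also lies in the great sphere $S=\Sp^3\cap e^\perp$.
We orient $\Sigma$ by $\nu$ and $S$ by $e$.
At both vertices the two surfaces have the same oriented tangent plane, so they induce the same cyclic order on the edges.
These cyclic orders determine the regular neighbourhood of a graph in an oriented surface.
Hence $U$ is homeomorphic to a regular neighbourhood of $Z$ in $S$.
But a compact planar surface with $c\geq1$ components and Euler characteristic $-4$ has $4+2c\geq6$ boundary circles.
This is a contradiction.
\end{proof}

In the two remaining proofs we use that a closed, connected, nonorientable surface embedded in the orientable manifold $L_m$ is one-sided.
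It is therefore nonzero in $H_2(L_m)$, and Lemma~\ref{lem:genus} applies to it.

\begin{proof}[Proof of Theorem \ref{thm:classification}]
Let $M\subset\RP^3$ be a closed, connected, embedded minimal surface.
If $M$ were a sphere, its preimage would consist of two disjoint minimal spheres in $\Sp^3$.
This is impossible, since any two closed minimal surfaces in $\Sp^3$ intersect \cite{Frankel1966}.
If $M$ is diffeomorphic to $N_h$, then Lemma~\ref{lem:genus} with $m=1$ shows that $h$ is odd and that the preimage of $M$ is connected with genus $h-1$.
By Lemma~\ref{lem:genus_two}, $h\neq3$.

Conversely, a great sphere projects to $N_1$, and for odd $h\geq5$ the surface $\Xi_{h-1}$ projects to $N_h$.
Given $1\leq\gamma\in\N$, Lawson's embedded minimal surface $\xi_{2\gamma-1,1}$ has genus $2\gamma-1$.
In suitable coordinates it is invariant under $(e^{\pi i/\gamma},1)$ and $(1,-1)$ by \cite[\S\,6]{Lawson1970}, and hence under the antipodal map.
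Its quotient in $\RP^3$ has the even Euler characteristic $2-2\gamma$.
By the first part of the proof it is orientable, so it has genus $\gamma$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lens}]
If $N_h$ embeds smoothly in $L_m$, then $h$ is odd and at least $3$ by Lemma~\ref{lem:genus}.
Conversely, let $h\geq3$ be odd and set $n=m(h-2)$.
Then $G_m\subset G_n$ by \eqref{eqn:group}, so $\Xi_{n+1}$ is $G_m$-invariant.
Its quotient is a closed, connected, embedded minimal surface in $L_m$ with Euler characteristic $-2n/(2m)=2-h$.
This number is odd, so the quotient is diffeomorphic to $N_h$.
\end{proof}

\end{document}
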